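\documentclass[11pt]{article}

\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\E}{\mathbb E}
\newcommand{\ii}{\mathrm i}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Rav}{R^{\mathrm{av}}}

\title{The Cusp Method for Higher-Order Code Bounds:\\
Zero-Error Adder Codes and the Optimal Average-Radius List Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For \(k\ge2\), let \(C_k\) be the supremal sum rate of binary codes
\(A_1,\dots,A_k\) whose integer sums \(a_1+\dots+a_k\) are all distinct.  This
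is the zero-error sum capacity of the binary adder channel.  Its Shannon sum
capacity is the entropy \(H_k\) of the binomial law \(\mathrm{Bin}(k,1/2)\).
For \(0<p<1/2\), let \(\Rav_L(p)\) be the optimal rate of binary codes in which
no \(L\) codewords have average relative distance at most \(p\) from a common
center.  We prove
\begin{gather*}
 C_2\le1.48<\tfrac32=H_2,\qquad C_k<H_k\quad(k\ge2),\\
 1-h(p)-\frac1L\le\Rav_L(p)\le1-h(p)-\frac{c_p}{L}\qquad(L\ge2),
\end{gather*}
where \(h\) is the binary entropy and \(c_p>0\).  The first line lowers the
exponent \(3/2\), which dates from 1969, and shows that forbidding errors costs
sum rate for every number of users.  The second shows that average-radius list
decoding at gap \(\varepsilon\) from capacity needs list size
\(\Theta(1/\varepsilon)\), so random codes are optimal up to a constant factor.
The previous lower bound was \(\Omega(1/\sqrt\varepsilon)\).

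Both problems constrain more than two codewords at a time.  We show that, near
the classical bound, such a constraint forces a cusp in the exponent of a
two-point distance distribution.  A spectral argument then rules the cusp out.
\end{abstract}

\section{Introduction}

Let \(R_2(\delta)\) be the optimal asymptotic rate of binary codes of relative
distance \(\delta\).  The best known upper bounds on it come from the
distribution of distances between two codewords, through Delsarte's linear
program \cite{Del73,MRRW77}.  In 2026 the bounds of \cite{MRRW77} were improved
by moving projections \cite{OAI26}, by classical--quantum channels \cite{AG26},
and by the honeycomb and Horn--channel hierarchies of Gay, Jeronimo, and Liu
\cite{GJL26}.  Salmon then computed the exact exponent of Delsarte's program and
showed that the channel bounds converge to it \cite{Sal26}.

Gay, Jeronimo, and Liu point to the difficulty that remains.  Constraints
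involving several codewords are easy to write down and strong at finite length,
but it is hard to extract an exponent from them.  The difficulty is sharpest in
problems whose very definition involves several codewords.  Unique decodability
on the adder channel is a condition on four words, and list decoding is a
condition on \(L\) words.  Both have a classical counting bound, which has been
hard to improve.

This leads to the question studied here:
\begin{center}
\emph{Can a constraint on many codewords be passed down to the two-point
spectrum\\ in a form that beats the counting bound at the exponential scale?}
\end{center}

\subsection{The cusp method and the main results}

We answer the question for both problems.  The distance distribution of a random
code has a smooth exponent.  A code that nearly meets the counting bound turns
out to have too few pairs at distances near one particular value, and the
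deficit in the exponent grows \emph{linearly} as one moves away from that value.
We call this a cusp.  Two-point spectral inequalities do not allow it.

\paragraph{Two users.}
Let \(A,B\subseteq\{\pm1\}^n\) have distinct sums, with \(|A||B|=2^{Sn}\).  An
inequality of van Tilborg \cite{vT78} shows that at most a fraction
\(2^{(3/2-S-|\gamma|/2)n}\) of the pairs have \(\ip ab=\gamma n\).  If \(S\) is
close to \(3/2\), the moment generating function of \(\ip ab\) is therefore
almost flat on a real interval.  Since \(A\) and \(B\) are large, the same
function is exponentially small on most of the imaginary axis.  These two facts
are incompatible for an entire function, and a quantitative version gives
\(S<1.48\).

\paragraph{Any number of users.}
With \(k\) users, the cusp appears in the coordinatewise product of any even
number of codewords.  An entropy argument finds one such product that splits
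into two large independent factors, and the same contradiction follows.

\paragraph{Lists.}
If one member of a list is unusually close to the center, the other \(L-1\)
members can each be farther away by an amount of order \(1/L\).  This gives a
one-sided cusp of slope \(1/L\) at the Elias distance \(2p(1-p)\).  The spectral
argument reaches a fixed distance below that point, so the loss in rate is of
order \(1/L\).

\subsection{Benchmark exponents and the formal statements}

Rates and entropies are in bits.  We write \(h\) for the binary entropy,
\(D(\cdot\|\cdot)\) for relative entropy, and \(d(x,y)\) for Hamming distance.
Words lie in \(\{\pm1\}^n\); passing to \(\{0,1\}^n\) changes none of the
definitions.

Nonempty codes \(A_1,\dots,A_k\subseteq\{\pm1\}^n\) are \emph{uniquely
decodable} if the map \((a_1,\dots,a_k)\mapsto a_1+\dots+a_k\in\mathbb Z^n\) is
injective on \(A_1\times\dots\times A_k\).  Their \emph{sum rate} is
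\(S=\frac1n\sum_j\log_2|A_j|\).  Let \(C_k\) be the supremum of \(S\) over all
lengths and all uniquely decodable tuples.  The benchmark is
\[
 C_k\le H_k=-\sum_{j=0}^k2^{-k}\binom kj\log_2\left(2^{-k}\binom kj\right),
\]
where \(H_k\) is the largest sum rate achievable with vanishing average error
\cite{Ahl73,Lia72,CW79}.  The sequence \(H_k\) is increasing, with \(H_2=3/2\),
\(H_3>1.81\), and \(H_4>2\).

\begin{theorem}[The Two-User Bound]
\label{thm:two}
For every \(n\ge1\), every uniquely decodable pair \(A,B\subseteq\{\pm1\}^n\)
satisfies
\[
 |A||B|<2^{1.48\,n}.
\]
In particular, \(C_2\le1.48\).
\end{theorem}

\begin{theorem}[Strict Separation from Shannon Capacity]
\label{thm:k}
For every \(k\ge2\), one has \(C_k<H_k\).
\end{theorem}

A code \(\cC\subseteq\{\pm1\}^n\) is \emph{\((p,L)\)-average-radius list
decodable} if
\[
 \sum_{j=1}^Ld(x_j,y)>Lpn
\]
for every \(y\in\{\pm1\}^n\) and all distinct \(x_1,\dots,x_L\in\cC\).  Let
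\(\Rav_L(p)\) be the limit superior, as \(n\to\infty\), of the largest rate of
such a code.  Then \(\Rav_2(p)=R_2(2p)\), and \(\Rav_L(p)\) increases to the
list-decoding capacity \(1-h(p)\) as \(L\to\infty\).

\begin{theorem}[The Optimal Average-Radius List Size]
\label{thm:list}
For every \(0<p<1/2\) there is \(c_p>0\) such that, for all \(L\ge2\),
\[
 1-h(p)-\frac1L\le\Rav_L(p)\le1-h(p)-\frac{c_p}L.
\]
\end{theorem}

The lower bound is the usual random coding bound.  The upper bound is the new
statement.

\subsection{Historical context and related work}

\paragraph{The adder channel.}
The bound \(C_2\le3/2\) goes back to Lindstr\"om \cite{Lin69}, and the best
constructions have sum rate about \(1.318\); see \cite{MO05}.  Van Tilborg
\cite{vT78} bounded the number of pairs \((a,b)\) at each distance.  Later upper
bounds treat unbalanced pairs.  When the rate of \(A\) tends to \(1\), Urbanke
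and Li \cite{UL98}, Ordentlich and Shayevitz \cite{OS16}, and Austrin, Kaski,
Koivisto, and Nederlof \cite{AKKN18} bound the rate of \(B\) by \(0.4921\),
\(0.4798\), and \(0.4228\), respectively; see also \cite{OPS20}.  To our
knowledge, no bound below \(3/2\) was known for the sum rate of general pairs.

The closest precursor of our argument is \cite{AKKN18}, which combines van
Tilborg's inequality with reverse hypercontractivity at a real noise parameter.
We use an imaginary parameter, through Beckner's inequality \cite{Bec75}.  The
degenerate case of our argument, in which all pairs are at the same distance, is
the theorem of Ahlswede, El Gamal, and Pang \cite{AEP84}.  For a single code
with distinct pairwise sums, Cohen, Litsyn, and Z\'emor \cite{CLZ01} combined a
similar pair count with linear programming bounds.

\paragraph{Potential theory.}
Salmon \cite{Sal26} studies the subharmonic log-modulus of the Laplace transform
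of a dual solution of Delsarte's program, in order to bound that program from
below.  We borrow this idea and apply it to the distance distribution of the
codes themselves.

\paragraph{List size.}
Blinovsky's bound \cite{Bli86} forces list size \(\Omega(\log(1/\varepsilon))\)
at rate \(1-h(p)-\varepsilon\).  For average radius, Guruswami and Narayanan
\cite{GN14} improved this to \(\Omega(1/\sqrt\varepsilon)\), against the upper
bound \(O(1/\varepsilon)\).  The use of a list with one specially placed
codeword comes from their paper.  Lower bounds on distance distributions were
developed in \cite{KL95,Lit99,BM05} and applied to list decoding in
\cite{ABL00,Pol16}.  Proposition~\ref{prop:pairsum} below is a statement of that
known type.  We give a short proof of the form we need, using Sidelnikov's
moment inequality \cite{Sid75}.  The proof gains a term of order \(\theta\) at a
cost of order \(\theta^2\log(1/\theta)\), the same tradeoff that drives the
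strict improvements in \cite{GJL26}.

\subsection{Proof overview}

The argument has four steps.
\begin{enumerate}[label=(\roman*),leftmargin=2.2em]
\item We prove an abstract inequality that converts decay of a characteristic
function into growth of the moment generating function.
\item For two users, van Tilborg's count bounds the growth from above, and
Beckner's inequality supplies the decay.  Comparing the two gives \(1.48\).
\item For \(k\) users, averaging over sign changes bounds the growth for every
even parity statistic.  An entropy inequality and an operator norm bound supply
the decay for one of them.
\item For lists, we bound a weighted count of pairs from below for every code,
and from above for list-decodable codes.
\end{enumerate}

\paragraph{Scope.}
We do not improve the known bounds on \(R_2(\delta)\) itself, and we do not
determine \(C_2\).  Theorem~\ref{thm:list} concerns average radius only, and
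gives no new bound for list decoding with the maximum radius.  The constants in
Theorems~\ref{thm:k} and~\ref{thm:list} are not optimized.  The arithmetic
behind Theorem~\ref{thm:two} can be checked by hand.

\paragraph{Organization.}
Section~\ref{sec:strip} contains the abstract inequality.
Sections~\ref{sec:two} and~\ref{sec:k} apply it to two users and to \(k\) users.
Section~\ref{sec:list} treats lists and can be read independently.
Appendix~\ref{app:integrals} evaluates three integrals.

\section{A strip inequality for moment generating functions}
\label{sec:strip}

For \(X>0\) and a measurable function \(g:[0,\infty)\to[0,\infty)\), put
\[
 \cI_X(g)=\int_0^\infty g\!\left(\frac{2Xt}{\pi}\right)\frac{dt}{\sinh^2t}.
\]

\begin{theorem}[Strip Inequality]
\label{thm:strip}
Let \(Z\) be a real random variable with finitely many values, and let
\(\varphi(z)=\E e^{zZ}\).  If \(|\varphi(\ii y)|\le e^{-g(y)}\) for all
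\(y\ge0\), then for every \(X>0\),
\[
 \ln\max\{\varphi(X),\varphi(-X)\}\ge\cI_X(g).
\]
\end{theorem}

\begin{proof}
The function \(|\varphi(\ii y)|\) is even in \(y\) and does not change when
\(Z\) is replaced by \(-Z\).  We may therefore assume \(\E Z\ge0\).  Jensen's
inequality then gives \(\varphi(x)\ge1\) for \(x\ge0\).

The function \(u=\ln|\varphi|\) is subharmonic, and it is bounded above on the
strip \(0\le\operatorname{Re}z\le X\).  On the two boundary lines,
\[
 u(\ii y)\le-g(|y|),\qquad u(X+\ii y)\le\ln\varphi(X).
\]
Seen from a real point \(x\in(0,X)\), the right line has harmonic measure
\(x/X\), and harmonic measure on the left line has density
\[
 P_x(y)=\frac1{2X}\cdot\frac{\sin(\pi x/X)}{\cosh(\pi y/X)-\cos(\pi x/X)};
\]
see \cite{Wid61}.  A subharmonic function that is bounded above on the strip is
at most the Poisson integral of its boundary values \cite{Ran95}.  Hence
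\[
 0\le u(x)\le\frac xX\ln\varphi(X)-2\int_0^\infty P_x(y)g(y)\,dy .
\]
Multiply by \(X/x\) and let \(x\downarrow0\).  For \(y>0\),
\[
 \frac{2X}{x}P_x(y)\longrightarrow\frac{\pi}{2X\sinh^2(\pi y/2X)}.
\]
Fatou's lemma and the substitution \(y=2Xt/\pi\) give
\(\ln\varphi(X)\ge\cI_X(g)\).
\end{proof}

\section{The two-user adder channel}
\label{sec:two}

Let \(A,B\subseteq\{\pm1\}^n\) be nonempty, with \(|A||B|=2^{Sn}\).  For
independent uniform \(a\in A\) and \(b\in B\), put
\[
 \varphi(z)=\E e^{z\ip ab}.
\]

\subsection{The real axis}

The first lemma is van Tilborg's inequality \cite{vT78} in generating-function
form.  It is the only place in this section where unique decodability is used.

\begin{lemma}
\label{lem:real}
If \(A,B\) are uniquely decodable, then for every \(X>0\),
\[
 \frac1n\ln\max\{\varphi(X),\varphi(-X)\}
 \le\left(\frac32-S\right)\ln2+\ln\cosh\left(X-\frac{\ln2}2\right).
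\]
\end{lemma}

\begin{proof}
The differences \(a-b\) are distinct, because \(a-b=a'-b'\) implies
\(a+b'=a'+b\).  A coordinate of \(a-b\) is \(0\) when \(a_ib_i=1\), and is
\(\pm2\) when \(a_ib_i=-1\).  Summing over all vectors in \(\{0,\pm2\}^n\) gives
\[
 \sum_{a\in A,\,b\in B}e^{X\ip ab}\le\left(e^X+2e^{-X}\right)^n .
\]
Using \(a+b\) in place of \(a-b\) gives the same bound for
\(\sum e^{-X\ip ab}\).  Finally,
\(e^X+2e^{-X}=2^{3/2}\cosh(X-\frac12\ln2)\).
\end{proof}

\subsection{The imaginary axis}

Give \(\{\pm1\}^n\) the uniform probability measure.  For complex \(\omega\),
define
\[
 (T_\omega f)(b)=2^{-n}\sum_{a\in\{\pm1\}^n}f(a)\prod_{i=1}^n(1+\omega a_ib_i).
\]
Beckner's inequality \cite[Lemmas~1 and~2]{Bec75} states that if \(1<q\le2\),
\(q'=q/(q-1)\), and \(\omega=\ii\sqrt{q-1}\), then
\begin{equation}\label{eq:beckner}
 \|T_\omega f\|_{q'}\le\|f\|_q
 \qquad\text{for every }f:\{\pm1\}^n\to\mathbb C.
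\end{equation}

\begin{lemma}
\label{lem:imag}
Put \(\Delta=(2-S)\ln2\) and \(t(y)=\min\{\sin^2y,\cos^2y\}\).  For every real
\(y\),
\[
 |\varphi(\ii y)|\le e^{-ng(y)},\qquad
 g(y)=-\frac12\ln\bigl(1-t(y)\bigr)-\Delta\,t(y).
\]
\end{lemma}

\begin{proof}
Write \(y=y_0+m\pi/2\), where \(m\) is an integer and \(|y_0|\le\pi/4\).  Then
\(t(y)=\sin^2y_0\).  By complex conjugation we may assume \(y_0\ge0\).  The case
\(y_0=0\) is the trivial bound \(|\varphi(\ii y)|\le1\), so assume \(y_0>0\).

Let \(\chi(a)=\prod_ia_i\).  Since \(e^{\ii\pi u/2}=\ii u\) for \(u=\pm1\),
\[
 e^{\ii y\ip ab}
 =\ii^{mn}\chi(a)^m\chi(b)^m(\cos y_0)^n
  \prod_{i=1}^n\bigl(1+\ii a_ib_i\tan y_0\bigr).
\]
Take \(q=1/\cos^2y_0\), so that \(\sqrt{q-1}=\tan y_0\).  Apply H\"older's
inequality and \eqref{eq:beckner} to the functions \(\chi^m\mathbf 1_A\) and
\(\chi^m\mathbf 1_B\).  The product of their \(q\)-norms is \(e^{-\Delta n/q}\),
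because \(|A||B|/4^n=e^{-\Delta n}\).  Therefore
\[
 |\varphi(\ii y)|
 \le(\cos y_0)^n\,e^{\Delta n}\,e^{-\Delta n/q}
 =\left(\cos y_0\cdot e^{\Delta\sin^2y_0}\right)^n. \qedhere
\]
\end{proof}

\subsection{The bound \texorpdfstring{\(1.48\)}{1.48}}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Suppose that \(A,B\) are uniquely decodable and \(S\ge1.48\).  Then
\(\Delta\le0.52\ln2<0.3605\), so
\[
 \kappa=\frac12-\Delta>0.1395.
\]
Put \(s=\sin^22y\).  The series for \(\sqrt{1-s}\) and \(\ln(1-t)\) give
\[
 t=\frac{1-\sqrt{1-s}}2\ge\frac s4+\frac{s^2}{16}+\frac{s^3}{32},
 \qquad
 g\ge\kappa t+\frac{t^2}4+\frac{t^3}6 .
\]
Substitute the first bound into the second and keep the terms of degree at most
three.  All discarded terms are nonnegative, so
\begin{align*}
 g&\ge\frac\kappa4\,s+\left(\frac\kappa{16}+\frac1{64}\right)s^2
      +\left(\frac\kappa{32}+\frac1{96}\right)s^3\\
  &\ge0.0348\,s+0.0243\,s^2+0.0147\,s^3 .
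\end{align*}
In particular, \(g\ge0\).

Take \(X=\frac58\ln2\).  Appendix~\ref{app:integrals} shows that
\begin{equation}\label{eq:three-integrals}
 \cI_X(s)>0.4223,\qquad \cI_X(s^2)>0.1132,\qquad \cI_X(s^3)>0.0635 .
\end{equation}
Theorem~\ref{thm:strip} and Lemma~\ref{lem:imag} now give
\begin{align*}
 \frac1n\ln\max\{\varphi(X),\varphi(-X)\}
 &\ge0.0348\cdot0.4223+0.0243\cdot0.1132+0.0147\cdot0.0635\\
 &>0.0183 .
\end{align*}
On the other hand, Lemma~\ref{lem:real} and \(\ln\cosh v\le v^2/2\) bound the
same quantity from above by
\[
 0.02\ln2+\frac12\left(\frac{\ln2}8\right)^2<0.0177 .
\]
This contradiction proves \(S<1.48\).
\end{proof}

\section{Strict separation for every number of users}
\label{sec:k}

Let \(A_1,\dots,A_k\) be uniquely decodable, with rates \(R_1,\dots,R_k\) and sum
rate \(S=H_k-\eta\).  Let \(a_j\in A_j\) be independent and uniform.  For
nonempty \(T\subseteq[k]\), let \(a_T\in\{\pm1\}^n\) be the coordinatewise
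product of the words \(a_j\) with \(j\in T\), and put
\[
 Z_T=\sum_{i=1}^n(a_T)_i,\qquad r(T)=\frac1nH(a_T).
\]
Thus \(r(\{j\})=R_j\).

\subsection{Sign changes and parity statistics}

\begin{lemma}
\label{lem:parity}
For each even \(m\) with \(2\le m\le k\) there is \(X_m>0\), depending only on
\(k\) and \(m\), such that
\begin{equation}\label{eq:parity-mgf}
 \E e^{\pm X_mZ_T}\le2^{\eta n}\qquad\text{whenever }|T|=m.
\end{equation}
Moreover, \(r([k])\ge1-\eta\).
\end{lemma}

\begin{proof}
For \(\sigma\in\{\pm1\}^k\), put \(s_\sigma=\sum_j\sigma_ja_j\).  The vector
\(s_\sigma\) determines the tuple \((a_j)\).  Indeed, if two tuples give the
same value, exchange their \(j\)th words for every \(j\) with \(\sigma_j=-1\).
The two new tuples have the same ordinary sum, so they are equal.

Let \(P\) be the law of a sum of \(k\) independent uniform signs.  By
injectivity,
\begin{equation}\label{eq:kraft}
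 \sum_{(a_j)\in A_1\times\dots\times A_k}P^{\otimes n}(s_\sigma)\le1
 \qquad\text{for every }\sigma .
\end{equation}
For \(u\in\{\pm1\}^k\), expand
\[
 \ell(u)=-\ln P(u_1+\dots+u_k)
 =\sum_{T\subseteq[k]}\widehat\ell(T)\prod_{j\in T}u_j .
\]
Then \(\widehat\ell(\varnothing)=H_k\ln2\).  If \(u\) has \(v\) negative
entries, then \(\ell(u)=\psi(v)\), where
\[
 \psi(v)=\ln(2^k/k!)+\ln\Gamma(v+1)+\ln\Gamma(k-v+1).
\]
For even \(m=|T|\ge2\), the coefficient \(\widehat\ell(T)\) is \(2^{-m}\) times
the mean of the \(m\)th forward difference of \(\psi\) at a
\(\mathrm{Bin}(k-m,1/2)\) point.  The derivatives of \(\ln\Gamma\) of positive
even order are positive on \((0,\infty)\).  Hence \(X_m=\widehat\ell(T)\) is
positive.

Fix \(\tau=\pm1\), and average over the sign patterns with
\(\prod_{j\in T}\sigma_j=\tau\).  Only the Fourier terms indexed by
\(\varnothing\) and \(T\) survive, so the average of
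\(-\ln P^{\otimes n}(s_\sigma)\) is
\[
 nH_k\ln2+\tau X_mZ_T .
\]
The arithmetic--geometric mean inequality and \eqref{eq:kraft} give
\(\sum_{(a_j)}e^{-\tau X_mZ_T}\le2^{H_kn}\).  Dividing by \(2^{Sn}\) proves
\eqref{eq:parity-mgf}.

Since \(s_\sigma\) is uniform on a set of size \(2^{Sn}\), the relative entropy
of its law with respect to \(P^{\otimes n}\) is
\(\E[-\log_2P^{\otimes n}(s_\sigma)]-Sn\).  The average of this quantity over
all \(\sigma\) is \(\eta n\).  Choose \(\sigma\) for which it is at most
\(\eta n\).  The word \(a_{[k]}\) is a coordinatewise function of \(s_\sigma\),
and that function maps \(P\) to a uniform sign.  Data processing gives
\(n-H(a_{[k]})\le\eta n\).
\end{proof}

\subsection{A product with two large factors}

Define
\[
 \mu=\max\bigl\{R_j+r(T\setminus\{j\}):\ |T|\text{ even},\ j\in T\bigr\}.
\]

\begin{lemma}
\label{lem:split}
There are \(\gamma,\eta_0>0\), depending only on \(k\), such that
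\(\eta\le\eta_0\) implies \(\mu\ge1+\gamma\).
\end{lemma}

\begin{proof}
Let \(|T|\ge2\) be even.  For \(j\in T\),
\[
 \frac1nH(a_j\mid a_T)=R_j+r(T\setminus\{j\})-r(T)\le\mu-r(T).
\]
Given \(a_T\), any \(|T|-1\) of the words \((a_j)_{j\in T}\) determine the last
one.  Thus \(\sum_{j\in T}R_j-r(T)\le(|T|-1)(\mu-r(T))\), or equivalently
\begin{equation}\label{eq:even-set}
 \sum_{j\in T}R_j\le\mu+(|T|-2)\bigl(\mu-r(T)\bigr).
\end{equation}

If \(k\) is even, take \(T=[k]\).  Lemma~\ref{lem:parity} gives
\begin{equation}\label{eq:k-even}
 H_k-\eta\le\mu+(k-2)(\mu-1+\eta).
\end{equation}

If \(k\) is odd, we use the sets \([k]\setminus\{j\}\).  Independence of the
words gives
\[
 \sum_j\bigl(H(a_{[k]})-H(a_{[k]\setminus\{j\}})\bigr)
 =\sum_jI(a_j;a_{[k]})\le H(a_{[k]}).
\]
Hence \(\sum_jr([k]\setminus\{j\})\ge(k-1)(1-\eta)\).  Summing
\eqref{eq:even-set} over these \(k\) sets yields
\begin{equation}\label{eq:k-odd}
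 (k-1)(H_k-\eta)\le k\mu+(k-3)\bigl(k\mu-(k-1)(1-\eta)\bigr).
\end{equation}

At \(\mu=1\) and \(\eta=0\), inequality \eqref{eq:k-even} reads \(H_k\le1\), and
\eqref{eq:k-odd} reads \(H_k\le(2k-3)/(k-1)\).  Both are false, since
\(H_2=3/2\), \(H_3>3/2\), and \(H_k>2\) for \(k\ge4\).  The right-hand sides
increase with \(\mu\), so the lemma follows by continuity.
\end{proof}

\subsection{The separation}

\begin{proof}[Proof of Theorem~\ref{thm:k}]
We bound \(\eta\) from below in terms of \(k\), and may assume
\(\eta\le\eta_0\).  Cartesian powers preserve unique decodability and all the
rates, so we may also take \(n\) as large as we wish.

By Lemma~\ref{lem:split}, there are an even set \(T\) and \(j\in T\) such that
\(v=a_{T\setminus\{j\}}\) has entropy \(\rho n\) with
\[
 R_j+\rho\ge1+\gamma .
\]
The words \(v\) and \(a_j\) are independent, and \(Z_T=\ip v{a_j}\).  Let \(G\)
be the set of values of \(v\) whose probability is at most
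\(2^{-(\rho-\gamma/4)n}\).  Every value taken by \(v\) has probability at least
\(2^{-kn}\), and \(\rho\ge\gamma\).  Computing the entropy of \(v\) gives
\(\rho\le\rho-\gamma/4+k\Pr[v\in G]\).  Thus \(\Pr[v\in G]\ge\gamma/(4k)\).

Put \(\varphi(z)=\E[e^{zZ_T}\mid v\in G]\) and \(X=X_{|T|}\).  By
\eqref{eq:parity-mgf},
\begin{equation}\label{eq:k-real}
 \varphi(\pm X)\le\frac{4k}\gamma\,2^{\eta n}.
\end{equation}

The matrix \((e^{\ii y\ip va})_{v,a\in\{\pm1\}^n}\) is the \(n\)th tensor power
of a normal matrix with eigenvalues \(2\cos y\) and \(2\ii\sin y\).  The law of
\(a_j\) has squared \(\ell_2\)-norm \(2^{-R_jn}\).  The conditional law of \(v\)
has squared \(\ell_2\)-norm at most \((4k/\gamma)2^{-(\rho-\gamma/4)n}\).
Therefore
\[
 |\varphi(\ii y)|\le\sqrt{4k/\gamma}\;2^{-(1/2+3\gamma/8)n}
 \bigl(2\max\{|\cos y|,|\sin y|\}\bigr)^n .
\]
Choose an interval \(J\subset(0,\infty)\) around \(\pi/4\), depending only on
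\(\gamma\), on which \(2\max\{|\cos y|,|\sin y|\}\le2^{1/2+\gamma/8}\).  For
large \(n\), we have \(|\varphi(\ii y)|\le2^{-\gamma n/5}\) on \(J\).  Elsewhere
we use \(|\varphi(\ii y)|\le1\).  Theorem~\ref{thm:strip} and \eqref{eq:k-real}
give
\[
 \eta n+\log_2(4k/\gamma)\ge\frac{\gamma n}5\,\cI_X(\mathbf 1_J).
\]
Letting \(n\to\infty\) shows that
\(\eta\ge\frac\gamma5\min_m\cI_{X_m}(\mathbf 1_J)\).  This lower bound is
positive and depends only on \(k\).
\end{proof}

\section{The optimal list size for average radius}
\label{sec:list}

Here both members of a pair come from the same code, so the diagonal must be
removed before a spectral inequality can be used.  We remove it by truncating
the exponential series.

\subsection{A weighted count of pairs}

\begin{lemma}
\label{lem:sidelnikov}
Fix \(0<\beta\le1/2\) and put \(\lambda=\tanh\beta\).  Let \(n\) be sufficiently
large and \(N\ge\exp\bigl(4\beta^2\ln(e/\beta)\,n\bigr)\).  Then all vectors
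\(v_1,\dots,v_N\in[-\sqrt\lambda,\sqrt\lambda]^n\) satisfy
\[
 \sum_{j\ne l}\prod_{i=1}^n(1+v_{j,i}v_{l,i})\ge\frac{N^2}4 .
\]
\end{lemma}

\begin{proof}
Round each \(v_{j,i}/\sqrt\lambda\) independently to a sign \(b_{j,i}\) with
that mean.  For \(j\ne l\),
\[
 \prod_i(1+v_{j,i}v_{l,i})
 =\E\prod_i(1+\lambda b_{j,i}b_{l,i})
 =\frac{\E e^{\beta\ip{b_j}{b_l}}}{\cosh^n\beta}.
\]
It is therefore enough to prove
\(\sum_{j\ne l}e^{\beta\ip{b_j}{b_l}}\ge\frac14N^2\cosh^n\beta\) for arbitrary
sign vectors.

Let \(W\) be a sum of \(n\) independent uniform signs.  For each integer
\(m\ge0\), the kernel \(\ip b{b'}^m\) is a nonnegative combination of the
kernels \(\prod_{i\in I}b_ib'_i\), with constant term \(\E W^m\).  This gives
Sidelnikov's inequality
\[
 \sum_{j,l}\ip{b_j}{b_l}^m\ge N^2\,\E W^m .
\]
Let \(K\) be the least odd integer with \(K\ge3\beta^2n+1\).  Since \(K\) is
odd, \(e^u\ge\sum_{m\le K}u^m/m!\) for every real \(u\).  Hence
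\[
 \sum_{j\ne l}e^{\beta\ip{b_j}{b_l}}
 \ge N^2\sum_{m\le K}\frac{\beta^m\,\E W^m}{m!}
     -N\sum_{m\le K}\frac{(\beta n)^m}{m!}.
\]
The moments of \(W\) are nonnegative, so
\[
 \sum_{m>K}\frac{\beta^m\,\E W^m}{m!}
 \le2^{-K}\cosh^n(2\beta)\le2^{-K}e^{2\beta^2n}\le\frac12 .
\]
Also,
\[
 \sum_{m\le K}\frac{(\beta n)^m}{m!}\le\beta^{-K}e^{\beta^2n}\le\frac N4
\]
for large \(n\).  The sum over distinct pairs is thus at least
\(N^2(\cosh^n\beta-\frac34)\ge\frac14N^2\cosh^n\beta\).
\end{proof}

The next proposition says that a code of rate near \(1-h(p)\) has as many pairs
as a random code, under a weighting centered strictly below \(2p(1-p)\).

\begin{proposition}
\label{prop:pairsum}
For each \(0<p<1/2\) there are \(\delta\in(p,2p(1-p))\) and \(\varepsilon_0>0\)
with the following property.  Every code \(\cC\subseteq\{\pm1\}^n\) of size
\(M\ge2^{(1-h(p)-\varepsilon_0)n}\), with \(n\) large, satisfies
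\[
 \sum_{\substack{x,x'\in\cC\\x\ne x'}}\delta^{d(x,x')}(1-\delta)^{n-d(x,x')}
 \ge M^2\,2^{-n-o(n)} .
\]
\end{proposition}

\begin{proof}
For small \(\theta>0\), set
\[
 t=p+\theta,\qquad s=1-2t,\qquad \delta=2p(1-p)-\frac\theta2,\qquad
 \nu=1-2\delta-s^2,\qquad \lambda=\frac{\nu}{(1-s)^2}.
\]
Then \(\nu>0\), and \(\lambda=\tanh\beta\) with \(\beta=O(\theta)\).  The
difference \(h(t)-h(p)\) has order \(\theta\).  Fix \(\theta\) so small that
\(\delta>p\), \(t<1/2\), \(\beta\le1/2\), and
\begin{equation}\label{eq:theta-choice}
 \frac{\ln2}2\bigl(h(t)-h(p)\bigr)\ge4\beta^2\ln(e/\beta).
\end{equation}
Put \(\varepsilon_0=(h(t)-h(p))/3\).

For \(x,y\in\{\pm1\}^n\), define
\[
 \omega(x,y)=\prod_i(1+sx_iy_i),\qquad
 v_i(x,y)=\frac{\sqrt\nu\,x_i}{1+sx_iy_i}\in[-\sqrt\lambda,\sqrt\lambda].
\]
For a uniform sign \(y_i\), the mean of
\((1+sx_iy_i)(1+sx'_iy_i)+\nu x_ix'_i\) is \(1+(1-2\delta)x_ix'_i\).  Taking the
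product over the coordinates gives
\begin{equation}\label{eq:factorization}
 2^n\delta^{d(x,x')}(1-\delta)^{n-d(x,x')}
 =\E_y\Bigl[\omega(x,y)\,\omega(x',y)
   \prod_i\bigl(1+v_i(x,y)v_i(x',y)\bigr)\Bigr].
\end{equation}
The expression inside the expectation is nonnegative.

Let \(\cL(y)=\{x\in\cC:d(x,y)=\lfloor tn\rfloor\}\).  On this list,
\(\omega(x,y)\) has a constant value \(\omega_0=2^{(1-h(t))n+O(1)}\).  The mean
list size is
\[
 \bar N=\E_y|\cL(y)|=M\,2^{-(1-h(t))n-o(n)} .
\]
By \eqref{eq:theta-choice} and the choice of \(\varepsilon_0\),
Lemma~\ref{lem:sidelnikov} applies to every list of size at least \(\bar N/2\).
Those lists account for at least half of \(\bar N\).  Summing
\eqref{eq:factorization} over distinct pairs therefore gives at least
\[
 \frac{\omega_0^2}4\,
 \E_y\bigl[|\cL(y)|^2\,\mathbf 1\{|\cL(y)|\ge\bar N/2\}\bigr]
 \ge\frac{\omega_0^2\bar N^2}{16}=M^22^{-o(n)}. \qedhere
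\]
\end{proof}

\subsection{The cusp of a list-decodable code}

\begin{lemma}
\label{lem:cusp}
Fix \(p\), \(L\), \(0<t<1/2\), and \(b>0\).  Let \(\cC\) be
\((p,L)\)-average-radius list decodable, and let \(x^*\in\cC\).  Let \(N_w\)
be the number of codewords at distance \(wn\) from \(x^*\), where
\(t\le w\le1-t\).  Put \(\alpha=(w-t)/(1-2t)\).  If either
\[
 t<p\qquad\text{or}\qquad \alpha+(L-1)t\le Lp-b,
\]
then \(N_w\le2^{(h(w)-h(t))n+o(n)}\), uniformly in \(w\).
\end{lemma}

\begin{proof}
We have \(w=\alpha(1-t)+(1-\alpha)t\).  Put
\(m_1=\lfloor\alpha(1-t)n\rfloor\) and \(m_2=\lfloor\alpha tn\rfloor\).  Choose
\(y\) uniformly at distance \(m_1+m_2\le\alpha n\) from \(x^*\).

Fix \(x\) at distance \(wn\) from \(x^*\).  Suppose that exactly \(m_1\) of the
coordinates where \(y\) differs from \(x^*\) are coordinates where \(x\) also
differs from \(x^*\).  Then \(d(x,y)=wn-m_1+m_2\le tn+1\).  This event has
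probability
\[
 \binom{wn}{m_1}\binom{(1-w)n}{m_2}\Big/\binom n{m_1+m_2}
 =2^{-(h(w)-h(t))n+O(\log n)} .
\]
Indeed, the exponent is the mutual information between a
\(\mathrm{Bernoulli}(\alpha)\) bit and the result of flipping it with
probability \(t\).

If \(N_w\) exceeds \(L\) times the reciprocal of this probability, then some
\(y\) has \(L\) such codewords within distance \(tn+1\).  When \(t<p\), these
\(L\) words violate list decodability for large \(n\).  Under the second
hypothesis, take \(x^*\) together with \(L-1\) of them.  Their total distance
from \(y\) is at most \((Lp-b)n+L\), which is again a violation.
\end{proof}

\subsection{The rate bound}

\begin{proof}[Proof of Theorem~\ref{thm:list}]
\emph{Lower bound.}
Choose \(M=\lfloor2^{Rn}\rfloor\) independent uniform words.  For a fixed center
and \(L\) fixed indices, the probability that the total distance is at most
\(Lpn\) is at most \(2^{-(1-h(p))Ln}\).  The expected number of violations is at
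most \(2^nM^L2^{-(1-h(p))Ln}\), which tends to zero when \(R<1-h(p)-1/L\).  A
sample with no violation repeats each word fewer than \(L\) times, so it yields
a code of asymptotic rate \(R\).

\smallskip
\noindent\emph{Upper bound.}
Take \(\delta\) and \(\varepsilon_0\) from Proposition~\ref{prop:pairsum}.  Fix
\(\zeta>0\) with \(p<\delta-\zeta\) and \(\delta+\zeta<2p(1-p)\), and put
\[
 b=\frac{2p(1-p)-\delta-\zeta}{2(1-2p)}>0 .
\]
Choose \(L_0\) with \(p+b/L_0<\delta-\zeta\).  These constants depend only on
\(p\).  Assume first that \(L\ge L_0\).

Let \(\cC\) be \((p,L)\)-average-radius list decodable, of rate
\(R\ge1-h(p)-\varepsilon_0/2\).  Every ball of radius \(pn\) contains fewer than
\(L\) codewords.  Passing greedily to a subcode, at the cost of a factor \(L\)
in size, we may assume that all distances exceed \(pn\).

Apply Proposition~\ref{prop:pairsum}, and average over the first codeword and
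the possible distances.  This gives \(x^*\in\cC\) and \(w>p\) such that
\begin{equation}\label{eq:one-distance}
 R-1\le\frac1n\log_2N_w-h(w)-D(w\|\delta)+o(1),
\end{equation}
where \(N_w\) counts the codewords at distance \(wn\) from \(x^*\).  There are
three cases.

\smallskip
\noindent\emph{Case 1: \(w>1-p\).}
These codewords lie within distance \(pn\) of \(-x^*\), so \(N_w<L\).  The
function \(h(w)+D(w\|\delta)\) is affine and increasing in \(w\).  Hence
\(R\le1-h(p)-D(p\|\delta)+o(1)\).

\smallskip
\noindent\emph{Case 2: \(p<w\le1-p\) and \(|w-\delta|>\zeta\).}
Apply Lemma~\ref{lem:cusp} with \(t<p\), and let \(t\) tend to \(p\).  By
\eqref{eq:one-distance} and Pinsker's inequality,
\(R\le1-h(p)-2\zeta^2+o(1)\).

\smallskip
\noindent\emph{Case 3: \(|w-\delta|\le\zeta\).}
Take \(t=p+b/L\), so that \(t<w<1/2\).  The ratio \((w-t)/(1-2t)\) increases in
\(w\) and decreases in \(t\).  Therefore
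\[
 \alpha\le\frac{\delta+\zeta-p}{1-2p}=p-2b,
 \qquad \alpha+(L-1)t\le Lp-b .
\]
Lemma~\ref{lem:cusp} and \eqref{eq:one-distance} give
\(R\le1-h(p+b/L)+o(1)\).

\smallskip
By concavity, \(h(p+b/L)-h(p)\ge b\,h'(\delta)/L\).  We have shown that for
\(L\ge L_0\),
\[
 \Rav_L(p)\le1-h(p)
 -\min\left\{\frac{\varepsilon_0}2,\ D(p\|\delta),\ 2\zeta^2,\
             \frac{b\,h'(\delta)}L\right\}.
\]
Finally, \(\Rav_L(p)\) is nondecreasing in \(L\), because deleting the farthest
word of a list does not increase its average distance.  The bound for \(L_0\)
therefore covers all smaller \(L\), after decreasing \(c_p\).
\end{proof}

\section*{Conclusion}

In both problems, a condition on several codewords reduces to a linear deficit
in a two-point count, and that deficit is enough to beat the classical bound.
For the adder channel, this separates the zero-error and Shannon sum capacities
for every number of users and gives \(C_2\le1.48\).  For average-radius list
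decoding, it determines the gap to capacity up to a constant factor.

The value of \(C_2\) remains open, and the constructions are still far below
\(1.48\).  Lemma~\ref{lem:imag} uses only the sizes of the two codes, so it is
the natural place to look for a better constant.  For list decoding with the
maximum radius, one close codeword does not help the others, and the gap between
list sizes \(\log(1/\varepsilon)\) and \(1/\varepsilon\) is untouched by our
argument.

\appendix

\section{Evaluation of the integrals}
\label{app:integrals}

Integrating \(1/\sinh^2t=4\sum_{j\ge1}je^{-2jt}\) term by term gives
\[
 \int_0^\infty\frac{1-\cos\xi t}{\sinh^2t}\,dt
 =\sum_{j\ge1}\frac{2\xi^2}{4j^2+\xi^2}
 =\frac{\pi\xi}2\coth\frac{\pi\xi}2-1 .
\]
Consequently, the function \(f_j(y)=1-\cos4jy\) satisfies
\(\cI_X(f_j)=4jX\coth(4jX)-1\).  For \(X=\frac58\ln2\) we have \(e^{8X}=32\), so
\begin{align*}
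 \cI_X(f_1)&=\frac52\cdot\frac{33}{31}\ln2-1=0.84466\ldots,\\
 \cI_X(f_2)&=5\cdot\frac{1025}{1023}\ln2-1=2.47251\ldots,\\
 \cI_X(f_3)&=\frac{15}2\cdot\frac{32769}{32767}\ln2-1=4.19892\ldots .
\end{align*}
The powers of \(s=\sin^22y\) are
\[
 s=\frac{f_1}2,\qquad s^2=\frac{4f_1-f_2}8,\qquad
 s^3=\frac{15f_1-6f_2+f_3}{32}.
\]
By linearity,
\[
 \cI_X(s)=0.42233\ldots,\qquad \cI_X(s^2)=0.11326\ldots,\qquad
 \cI_X(s^3)=0.06355\ldots,
\]
which proves \eqref{eq:three-integrals}.

\end{document}
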